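\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\sm}{sm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ori}{or}

\title{The simplicial volume of a three-manifold times an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the relative simplicial volume of $M\times[0,1]$ is exactly three times the simplicial volume of $M$, for every closed $3$-manifold $M$. This solves, in dimension four, the problem of computing the simplicial volume of some manifold whose boundary has positive simplicial volume. The lower bound is a case of an inequality that holds in all dimensions: a compact $n$-manifold $W$ with $\pi_1$-injective boundary satisfies $\|W,\partial W\|\ge c_n\|\partial W\|$, where $c_n$ is an explicit harmonic sum of order $\log n$. The constant $c_4=3/2$ is optimal. The upper bound comes from a chain of four simplices built from a hyperbolic bipyramid. We also improve the lower bound for the simplicial volume of the product of a hyperbolic $3$-manifold with a surface.
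\end{abstract}
\maketitle

\section{Introduction}

The simplicial volume of a compact oriented manifold is the infimum of the $\ell_1$-norms of its real fundamental cycles. There are many criteria for this number to vanish or to be positive, but it is rarely possible to say what a positive value is. To do so, one has to produce a cycle and a bounded cocycle, neither of which wastes anything. Gromov and Thurston did this for hyperbolic manifolds \cite{Gromov,Thurston}. For instance, a closed hyperbolic $3$-manifold has $\|M\|=\Vol(M)/v_3$, where $v_3=1.0149\ldots$ is the volume of the regular ideal tetrahedron. Bucher did it for manifolds covered by $\bH^2\times\bH^2$ \cite{Bucher08}.

Even less is known when the manifold has a boundary of positive simplicial volume. The first exact values were found by Bucher, Frigerio and Pagliantini \cite{BFP15}, in dimension three. They computed the simplicial volume of handlebodies, and they showed that the product of a closed surface $\Sigma$ with $I=[0,1]$ has simplicial volume $\frac52\|\Sigma\|$. In \cite{BFP17} they record that no exact value was known for any compact manifold $W$ of dimension at least four with $\|\partial W\|\neq0$. We solve this problem in dimension four.

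\begin{theorem}[Theorem \ref{thm:product}]\label{thm:intro_product}
For every closed oriented $3$-manifold $M$,
\[\|M\times I,\ M\times\partial I\|=3\,\|M\|.\]
In particular, if $M$ is hyperbolic, then $M\times I$ has simplicial volume $3\Vol(M)/v_3$.
\end{theorem}

Cutting the prism over each tetrahedron into four simplices gives the upper bound $4\|M\|$. In the other direction, an $n$-simplex has $n+1$ faces, so $\|W,\partial W\|\ge\|\partial W\|/(n+1)$ for every compact $n$-manifold, and the argument of \cite[Section 2]{BFP15} replaces $n+1$ by $n-1$. These estimates place the constant of Theorem \ref{thm:intro_product} between $2/3$ and $4$. For aspherical $3$-manifolds with $\pi_1$-injective boundary, the sharp inequality $\|W,\partial W\|\ge\frac54\|\partial W\|$ is proved in \cite{BFP15}. Our lower bound extends this inequality to every dimension, with no asphericity assumption.

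\begin{theorem}[Theorem \ref{thm:boundary} and Corollary \ref{cor:sharp}]\label{thm:intro_boundary}
Let $W$ be a compact oriented $n$-manifold, $n\ge2$, each of whose boundary components is $\pi_1$-injective. Then
\[\|W,\partial W\|\ \ge\ c_n\,\|\partial W\|,\qquad\text{where}\quad c_n=\frac12\sum_{k=1}^n\frac1{\min\{k,\,n+1-k\}}.\]
The constant $c_4=3/2$ is optimal, even among aspherical $4$-manifolds.
\end{theorem}

Note that $c_3=5/4$ and that $c_n>\log(n/2)$. Thus, for manifolds with $\pi_1$-injective boundary, the best constant tends to infinity with the dimension. We do not determine it for $n\ge5$; see Question \ref{q:sharp}.

The same method applies to some closed manifolds. If $M$ is a closed $3$-manifold and $\Sigma$ is a closed surface, Gromov's product inequalities \cite{Gromov} give $\|M\|\|\Sigma\|\le\|M\times\Sigma\|\le10\|M\|\|\Sigma\|$, and Bucher \cite{Bucher09} raised the lower constant to $5/3$. Let $v_8=3.6638\ldots$ be the volume of the regular ideal octahedron.

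\begin{theorem}[Theorem \ref{thm:surface}]\label{thm:intro_surface}
If $M$ is a closed oriented hyperbolic $3$-manifold and $\Sigma$ is a closed oriented hyperbolic surface, then
\[\|M\times\Sigma\|\ \ge\ \Big(\frac32+\frac{v_3}{v_8}\Big)\|M\|\,\|\Sigma\|\ >\ 1.777\,\|M\|\,\|\Sigma\|.\]
\end{theorem}

Here is where the number $3$ comes from. Consider a relative fundamental cycle of $M\times I$ with all vertices on the boundary, and sort its simplices by the numbers of vertices on the bottom and on the top. The types are $(4,1)$, $(3,2)$, $(2,3)$ and $(1,4)$. Each type separately has to account for the whole volume of $M$. A simplex of the first or last type accounts for the volume of at most one tetrahedron, and a simplex of one of the middle types for at most two. So the cycle has norm at least $(1+\frac12+\frac12+1)\|M\|$. For equality, the simplices of the middle types must project to bipyramids made of two regular ideal tetrahedra, and their faces of type $(2,2)$ must cancel against each other. They do cancel, because such a face has an orientation preserving symmetry that exchanges the axis of the bipyramid with an edge of its equator. We build a model chain in $\bH^3\times I$ from this observation and carry it to $M\times I$ by Thurston's smearing construction.

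The paper is organized as follows. Section \ref{sec:background} collects the facts that we use about bounded cohomology and introduces colourings. In Section \ref{sec:lower} we prove the inequality of Theorem \ref{thm:intro_boundary}. In Section \ref{sec:upper} we construct the model chain and prove Theorem \ref{thm:intro_product}. Section \ref{sec:surface} treats products with surfaces and depends only on Section \ref{sec:background}. We close with two questions in Section \ref{sec:questions}.

\section{Chains, bounded cochains, and colourings}\label{sec:background}

All coefficients are real. A general reference for this section is \cite{Frigerio}.

\subsection{Semi-norms and duality}
The $\ell_1$-norm on singular chains induces a semi-norm $\|\cdot\|_1$ on $H_k(X,Y)$. The \emph{simplicial volume} $\|W,\partial W\|$ of a compact oriented manifold is the semi-norm of its relative fundamental class, written $\|W\|$ when $W$ is closed. It is additive over components and multiplicative under finite covers.

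A \emph{relative cochain} is one that vanishes on simplices contained in $Y$. If $\psi$ is a relative cocycle and $\alpha\in H_k(X,Y)$, then $|\psi(\alpha)|\le\|\psi\|_\infty\|\alpha\|_1$. By the Hahn--Banach Theorem,
\begin{equation}\label{eq:duality}
\|\alpha\|_1=\max\{\psi(\alpha):\ \psi\text{ is a relative cocycle and }\|\psi\|_\infty\le1\}.
\end{equation}
An \emph{$\ell_1$-chain} is a countable combination of singular simplices with absolutely summable coefficients. Bounded cochains can be evaluated on $\ell_1$-chains. The boundary operator and the prism operator of a homotopy are bounded, so they extend to $\ell_1$-chains.

Let $X$ be a connected CW-complex with universal cover $\widetilde X$. A $\pi_1(X)$-invariant function on $\widetilde X^{k+1}$ defines a singular $k$-cochain on $X$, by evaluation on the vertices of a lift. No continuity is required. We call these \emph{vertex cochains}; they form a subcomplex.

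\begin{theorem}[Gromov \cite{Gromov}, Ivanov \cite{Ivanov}]\label{thm:GI}
The inclusion of the bounded vertex cochains into the bounded singular cochains induces an isometric isomorphism in cohomology. If $\pi_1(X)$ is amenable, then $H^k_b(X)=0$ for all $k\ge1$.
\end{theorem}

\begin{lemma}\label{lem:optimal}
A closed connected oriented $m$-manifold $N$ has a vertex $m$-cocycle $\omega$ with $\|\omega\|_\infty\le1$ and $\omega([N])=\|N\|$.
\end{lemma}

\begin{proof}
By \eqref{eq:duality} and Theorem \ref{thm:GI}, for each $j\ge1$ there is a vertex cocycle of norm at most $1+1/j$ that takes the value $\|N\|$ on $[N]$. Let $\omega$ be an accumulation point of these cocycles in the topology of pointwise convergence.
\end{proof}

We need the following special case of the relative mapping theorem only to treat connected sums. Call a CW-pair $(X,Y)$, with $X$ connected, \emph{good} if the inclusion of each component of $Y$ is injective on $\pi_1$ and bijective on all higher homotopy groups.

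\begin{theorem}[Blank {\cite[Corollary 9.12]{Blank}}]\label{thm:blank}
Let $f:(X,Y)\to(X',Y')$ be a map of good pairs. Suppose that $f$ induces a bijection $\pi_0(Y)\to\pi_0(Y')$, and isomorphisms on the fundamental groups of $X$ and of each component of $Y$. Then $f$ induces an isometric isomorphism in relative bounded cohomology.
\end{theorem}

By \eqref{eq:duality}, such a map preserves the semi-norm on relative homology.

\subsection{Colourings}\label{sec:colourings}
For a set $S$, let $C_k(S)$ be the vector space with basis $S^{k+1}$, with the boundary operator
\[\partial(s_0,\dots,s_k)=\sum_{j=0}^k(-1)^j(s_0,\dots,\widehat{s_j},\dots,s_k).\]
A \emph{colouring} is a map $S\to\{0,\dots,r\}$. The \emph{type} of a tuple is the vector $t=(t_0,\dots,t_r)$, where $t_i$ is the number of its entries of colour $i$. Let $\partial_i$ be the part of the sum above in which the deleted entry has colour $i$. Then $\partial=\partial_0+\dots+\partial_r$, and $\partial_i$ lowers $t_i$ by one. Comparing types in the identity $\partial^2=0$ gives
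\begin{equation}\label{eq:anticommute}
\partial_i^2=0\quad\text{and}\quad\partial_i\partial_j=-\partial_j\partial_i.
\end{equation}

Let $A_k(S)$ be the quotient of $C_k(S)$ in which permuting the entries of a tuple multiplies it by the sign of the permutation. We write the class of a tuple as a \emph{word} $s_0s_1\cdots s_k$ in anticommuting letters. The operators $\partial$ and $\partial_i$ descend to $A_\bullet(S)$.

\subsection{The volume cocycle}\label{sec:volume}
Let $G=\Isom(\bH^3)$ be the full isometry group and $\varepsilon:G\to\{\pm1\}$ the orientation character. The signed volume $\vol(x_0,\dots,x_3)$ of a geodesic tetrahedron is an alternating cocycle on the set $\bH^3\cup\partial\bH^3$. It satisfies $|\vol|\le v_3$ and $\vol(gx)=\varepsilon(g)\vol(x)$. For any map $\rho:\bH^3\to\bH^3\cup\partial\bH^3$ and any $x\in(\bH^3)^4$, the prism formula gives
\begin{equation}\label{eq:prism}
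\vol(\rho x)-\vol(x)=\beta_\rho(\partial x),\qquad
\beta_\rho(x_0,x_1,x_2)=\sum_{j=0}^2(-1)^j\vol(x_0,\dots,x_j,\rho x_j,\dots,\rho x_2).
\end{equation}

Finally, we recall the simplicial volume of $3$-manifolds \cite{Gromov,Soma,Thurston}. It is additive under connected sums. By geometrization, a closed oriented irreducible $3$-manifold $M$ is cut by finitely many incompressible tori, possibly none, into Seifert fibered pieces and finite volume hyperbolic pieces. The Seifert pieces have zero relative simplicial volume, and
\begin{equation}\label{eq:soma}
\|M\|=\sum_{P\text{ hyperbolic}}\Vol(P)/v_3 .
\end{equation}

\section{Manifolds with $\pi_1$-injective boundary}\label{sec:lower}

We extend an optimal cocycle from each lift of the boundary to the whole universal cover, and we weight it according to the number of vertices that lie on that lift.

\begin{theorem}\label{thm:boundary}
If $W$ is a compact oriented $n$-manifold with $\pi_1$-injective boundary, $n\ge2$, then $\|W,\partial W\|\ge c_n\|\partial W\|$.
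\end{theorem}

\begin{proof}
We may assume that $W$ is connected. Let $\Gamma=\pi_1(W)$, and let $\mathcal B$ be the set of components of $\partial\widetilde W$. For each component $N$ of $\partial W$, with the boundary orientation, choose $B\in\mathcal B$ over $N$. By hypothesis, $B$ is the universal cover of $N$, and its deck group is the stabilizer $\Gamma_B\le\Gamma$. Since $\Gamma_B$ acts freely on $\widetilde W$, the identity of $B$ extends to a $\Gamma_B$-equivariant map of sets $\widetilde W\to B$. Let $\omega_B:\widetilde W^n\to\bR$ be the pullback under this map of the cocycle on $N$ given by Lemma \ref{lem:optimal}. For $\gamma\in\Gamma$, put $\omega_{\gamma B}(\tau)=\omega_B(\gamma^{-1}\tau)$. We now have a $\Gamma$-equivariant family $(\omega_B)_{B\in\mathcal B}$ of $(n-1)$-cocycles on the set $\widetilde W$, each of norm at most $1$.

Define weights by
\[w_0=0,\qquad w_k-w_{k-1}=\frac{k}{(n+1)\min\{k,\,n+1-k\}}\quad(1\le k\le n).\]
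Pairing the terms $k$ and $n+1-k$ shows that $w_n=c_n$. For a tuple $\tau$ of points of $\widetilde W$, let $k_B(\tau)$ be the number of its entries that lie in $B$. For $\tau\in\widetilde W^n$, set
\[f_B(\tau)=w_{k_B(\tau)}\,\omega_B(\tau)\quad\text{and}\quad f(\tau)=\sum_{B\in\mathcal B}f_B(\tau).\]
Because $w_0=0$, the sum has at most $n$ non-zero terms. The function $f$ is $\Gamma$-invariant, so it is a vertex cochain on $W$.

Fix $\sigma\in\widetilde W^{n+1}$ and $B\in\mathcal B$, and let $k=k_B(\sigma)$. If $k=0$ or $k=n+1$, then all faces of $\sigma$ have the same weight, and $f_B(\partial\sigma)=0$. Suppose that $1\le k\le n$. Give the points of $B$ colour $1$ and all other points colour $0$. Since $\omega_B$ is a cocycle, $\omega_B(\partial_0\sigma)=-\omega_B(\partial_1\sigma)$. The left side has $n+1-k$ terms and the right side has $k$ terms, so both are at most $\min\{k,n+1-k\}$ in absolute value. Hence
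\[|f_B(\partial\sigma)|=|w_k\,\omega_B(\partial_0\sigma)+w_{k-1}\,\omega_B(\partial_1\sigma)|
=(w_k-w_{k-1})\,|\omega_B(\partial_0\sigma)|\le\frac{k}{n+1}.\]
The members of $\mathcal B$ are disjoint, so $\sum_Bk_B(\sigma)\le n+1$, and therefore $\|\delta f\|_\infty\le1$.

A simplex in $\partial W$ lifts into a single $B\in\mathcal B$. It follows that $\delta f$ is a relative cocycle, and that $f$ restricts on each component of $\partial W$ to $w_n$ times the cocycle of Lemma \ref{lem:optimal}. If $u$ is a relative fundamental cycle of $W$, then $\partial u$ is a fundamental cycle of $\partial W$, and so
\[\|W,\partial W\|\ge\delta f(u)=f(\partial u)=c_n\|\partial W\|.\qedhere\]
\end{proof}

\section{Efficient prisms over hyperbolic $3$-manifolds}\label{sec:upper}

In this section we show that Theorem \ref{thm:boundary} is an equality for $M\times I$ when $M$ has dimension three. We first find a chain whose interior faces cancel up to isometry, and then we average over isometries to make them cancel exactly.

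\subsection{The model chain}
Let $S=\bH^3\times\{0,1\}$, with $G$ acting on the first factor. For $x\in\bH^3$, we write $x$ for the letter $(x,0)$ and $\bar x$ for the letter $(x,1)$. More generally, a bar over a chain exchanges the two levels. For $u,v\in A_k(S)$, write $u\equiv v$ if $u-v$ lies in the span of the chains $gw-\varepsilon(g)w$, where $g\in G$ and $w\in A_k(S)$.

Suppose that the letters of a word $u$ project into one totally geodesic plane of $\bH^3$. The reflection in that plane fixes $u$, so $u\equiv-u$, and hence
\begin{equation}\label{eq:planar}
u\equiv0 .
\end{equation}

Fix $\ell>0$. Let $a,b,c$ be the vertices of an equilateral triangle with sides of length $\ell$. On the line that meets its plane orthogonally at its center, let $p$ and $q$ be the two points at distance $\ell/2$ from the center. Thus
\begin{equation}\label{eq:distances}
d(a,b)=d(p,q)=\ell\quad\text{and}\quad d(a,p)=d(a,q)=d(b,p)=d(b,q).
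\end{equation}
Let $V_\ell=|\vol(a,b,c,p)|$. As $\ell\to\infty$, we can let the four vertices travel along fixed rays from the center of the triangle. The tetrahedra then increase to a regular ideal tetrahedron, so $V_\ell\to v_3$.

\begin{proposition}\label{prop:model}
Let $E=abc\,p\,\bar p+\frac12\,abc\,\bar p\,\bar q$ and $C=\bar E-E\in A_4(S)$. Then
\[\partial C\equiv\bar a\bar b\bar c\,\bar p-abc\,p.\]
\end{proposition}

\begin{proof}
We have
\begin{align*}
\partial(abc\,p\,\bar p)&=(ab+bc+ca)\,p\,\bar p-abc\,\bar p+abc\,p,\\
\partial(abc\,\bar p\,\bar q)&=(ab+bc+ca)\,\bar p\,\bar q-abc\,\bar q+abc\,\bar p.
\end{align*}
Each of the first three words on the first line projects to three points, so \eqref{eq:planar} applies to it. The first three words on the second line are permuted by the rotation of order three about the line $pq$. The reflection in the plane of the triangle gives $abc\,\bar q\equiv-abc\,\bar p$. Therefore
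\[\partial E\equiv(abc\,p-abc\,\bar p)+\tfrac12(3\,ab\,\bar p\,\bar q+2\,abc\,\bar p)=abc\,p+\tfrac32\,ab\,\bar p\,\bar q .\]
Exchanging levels, we get $\partial\bar E\equiv\bar a\bar b\bar c\,\bar p+\frac32\,\bar a\bar b\,p\,q$.

By \eqref{eq:distances}, the permutation $(a\,p)(b\,q)$ preserves the distances between the points $a,b,p,q$, so it extends to an isometry $g$. These four points are not coplanar and the permutation is even, so $g$ preserves orientation. Thus
\[ab\,\bar p\,\bar q\equiv g(ab\,\bar p\,\bar q)=p\,q\,\bar a\bar b=\bar a\bar b\,p\,q,\]
and the two terms with coefficient $\frac32$ cancel in $\partial C$.
\end{proof}

\subsection{Smearing}
We use Thurston's smearing \cite[Chapter 6]{Thurston} in its discrete form; compare \cite{FP}. For a space $X$, let $i_0,i_1:X\to X\times I$ be the inclusions of the bottom and the top.

\begin{lemma}\label{lem:smear}
Let $P=\Gamma\backslash\bH^3$ be a complete oriented hyperbolic $3$-manifold of finite volume. For each $\ell>0$ there are a locally finite $3$-dimensional $\ell_1$-cycle $z$ in $P$ and a $4$-dimensional $\ell_1$-chain $Z$ in $P\times I$ such that
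\begin{enumerate}[(i)]
\item $\partial Z=i_1z-i_0z$ and $\|Z\|_1\le3$, and
\item $z$ represents $\pm V_\ell/\Vol(P)$ times the locally finite fundamental class of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a locally finite Borel partition of $P$ into sets contained in embedded balls of radius at most $1/2$, and mark one point in each set. Lifting, we get a $\Gamma$-equivariant Borel map $\rho:\bH^3\to\bH^3$ with locally finite image that moves each point by at most $1$. Let $\rho$ act on $S$ through the first factor.

A tuple $s\in S^{k+1}$ spans a singular simplex in $\bH^3\times I$ whose first coordinate is the straight simplex, parameterized projectively in the hyperboloid model, and whose second coordinate is affine. Let $[s]$ be its projection to $P\times I$. Let $\mu$ be the $G$-invariant probability measure on $\Gamma\backslash G$, and define
\[\sm(s_0\cdots s_k)=\frac1{(k+1)!}\sum_{\pi}\sgn(\pi)\int_{\Gamma\backslash G}\varepsilon(g)\,[\rho gs_{\pi(0)},\dots,\rho gs_{\pi(k)}]\,d\mu(g),\]
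where $\pi$ runs over the permutations of $\{0,\dots,k\}$. The simplices that occur here have bounded diameter, and their vertices lie in a locally finite set. So the right side is a locally finite $\ell_1$-chain of norm at most $1$. The map $\sm$ commutes with $\partial$. By invariance of $\mu$, we have $\sm(gu)=\varepsilon(g)\sm(u)$, so $u\equiv v$ implies $\sm(u)=\sm(v)$.

Define $z$ by $i_0z=\sm(abc\,p)$, so that $i_1z=\sm(\bar a\bar b\bar c\,\bar p)$, and let $Z=\sm(C)$. Every word with three letters satisfies \eqref{eq:planar}, so $z$ is a cycle. Property (i) follows from Proposition \ref{prop:model}, because the coefficients of $C$ have absolute values $1,\frac12,\frac12,1$.

Write $z=\sum_jz_j\sigma_j$, and suppose that $z$ represents $\lambda$ times the locally finite fundamental class. Then $z$ has local degree $\lambda$ at almost every point of $P$. Since $\sum_j|z_j|v_3<\infty$, we can integrate term by term. With $\tau=(a,b,c,p)$, equation \eqref{eq:prism} gives
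\[\lambda\Vol(P)=\sum_jz_j\vol(\sigma_j)=\int\varepsilon(g)\vol(\rho g\tau)\,d\mu(g)
=\vol(\tau)+\int\varepsilon(g)\,\beta_\rho(g\,\partial\tau)\,d\mu(g).\]
The function $\beta_\rho$ is bounded, Borel, and $\Gamma$-invariant. Each face of $\tau$ is fixed by a reflection $r$, and the substitution $g\mapsto gr$ shows that this face contributes zero to the last integral. Hence $|\lambda|=V_\ell/\Vol(P)$, which is (ii).
\end{proof}

\subsection{The exact value}
We can now prove Theorem \ref{thm:intro_product}.

\begin{theorem}\label{thm:product}
If $M$ is a closed oriented $3$-manifold, then $\|M\times I,M\times\partial I\|=3\|M\|$.
\end{theorem}

\begin{proof}
We may assume that $M$ is connected. Theorem \ref{thm:boundary} gives the lower bound $c_4\cdot2\|M\|=3\|M\|$. For the upper bound, let $\Pi:C_k(M)\to C_{k+1}(M\times I)$ be the prism operator. It has norm at most $k+1$ and satisfies $\partial\Pi+\Pi\partial=i_1-i_0$. For a suitable orientation of $M\times I$, it takes fundamental cycles to relative fundamental cycles.

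\medskip\noindent\textbf{Case 1.} Assume that $M$ is irreducible. By \eqref{eq:duality}, there is a relative $4$-cocycle $\psi$ on $M\times I$ with $\|\psi\|_\infty\le1$ that realizes the simplicial volume. Then $\phi=\psi\circ\Pi$ is a bounded $3$-cocycle on $M$, and
\[\phi([M])=\|M\times I,M\times\partial I\|.\]
Cut $M$ along tori into open geometric pieces, as in Section \ref{sec:volume}, and let $U$ be a union of disjoint open product neighborhoods of the tori. By Theorem \ref{thm:GI}, the restriction of $\phi$ to $U$ has a bounded primitive. Extend it by zero to a bounded cochain $\theta$ on $M$. Then $\phi'=\phi-\delta\theta$ is a bounded relative cocycle on $(M,U)$. Each piece $P$ has a fundamental class $[P]\in H_3(P,P\cap U)$, and
\[\phi([M])=\phi'([M])=\sum_P\phi'([P]).\]
If $P$ is Seifert fibered, then $\|[P]\|_1=0$, so $\phi'([P])=0$.

Let $P$ be a hyperbolic piece, and take $z$ and $Z$ from Lemma \ref{lem:smear}. The chain $Z-\Pi z$ is an $\ell_1$-cycle in $M\times I$. Using the deformation retraction onto $M\times\{0\}$, we can write it as the sum of an $\ell_1$-chain in $M\times\{0\}$ and the boundary of an $\ell_1$-chain. The cocycle $\psi$ vanishes on both summands. Since $z$ is an $\ell_1$-cycle and $\theta$ is bounded, we obtain
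\[|\phi'(z)|=|\phi(z)|=|\psi(Z)|\le3.\]
On the other hand, $P\setminus U$ is compact, so all but finitely many simplices of $z$ lie in $U$. By Lemma \ref{lem:smear}(ii), the remaining simplices form a relative cycle in the class $\pm(V_\ell/\Vol(P))[P]$. Therefore $|\phi'([P])|\le3\Vol(P)/V_\ell$. Letting $\ell\to\infty$ and summing over the pieces, we get $\phi([M])\le3\|M\|$ from \eqref{eq:soma}.

\medskip\noindent\textbf{Case 2.} In general, write $M=M_1\#\cdots\#M_r$, where each $M_j$ is irreducible or is $S^2\times S^1$. The upper bound holds for $S^2\times S^1$, because its simplicial volume is zero and $\Pi$ is bounded. The pinch map $M\to X=M_1\vee\dots\vee M_r$ is an isomorphism on fundamental groups and takes $[M]$ to $\sum_j[M_j]$. The pairs $(M\times I,M\times\partial I)$ and $(X\times I,X\times\partial I)$ are good. By Theorem \ref{thm:blank} and the triangle inequality,
\[\|M\times I,M\times\partial I\|\le\sum_j\|M_j\times I,M_j\times\partial I\|\le3\sum_j\|M_j\|=3\|M\|.\qedhere\]
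\end{proof}

\begin{corollary}\label{cor:sharp}
Every compact oriented $4$-manifold $W$ that is an $I$-bundle over a closed $3$-manifold satisfies $\|W,\partial W\|=\frac32\|\partial W\|$. In particular, the constant $c_4=3/2$ cannot be improved, even for aspherical manifolds.
\end{corollary}

\begin{proof}
A finite cover of $W$ has the form $M\times I$ with $M$ closed and oriented, and both sides are multiplicative under finite covers. When the base is hyperbolic, $W$ is aspherical and both sides are positive.
\end{proof}

\section{Products with surfaces}\label{sec:surface}

We now replace the two ends of the interval by the three arcs into which an ideal triangle cuts the circle. In this section, $S=\partial\bH^3\times\partial\bH^2$, and $\omega$ is the alternating $3$-cocycle on $S$ given by the volume of the first coordinates.

\subsection{Cocycles from three colours}
Fix a colouring of $S$ by $\bZ/3$, and set $\Omega=\omega\circ\partial_2\partial_1$, a function on $6$-tuples. From \eqref{eq:anticommute} and $\omega\circ(\partial_0+\partial_1+\partial_2)=0$ we get
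\begin{equation}\label{eq:Omega}
\Omega=\omega\circ\partial_{i+1}\partial_i\quad\text{and}\quad\Omega\circ\partial_i=0\qquad\text{for all }i\in\bZ/3.
\end{equation}
Call a type \emph{full} if its three entries are positive. There are ten full types with sum $6$. For such a type $t$, let $\Omega_t$ be equal to $\Omega$ on tuples of type $t$, and zero on all other tuples.

\begin{lemma}\label{lem:types}
Each $\Omega_t$ is a cocycle. Any two of them differ by the coboundary of a bounded cochain that is supported on tuples of full type.
\end{lemma}

\begin{proof}
The first statement is immediate from \eqref{eq:Omega}. Let $s$ be a full type with sum $5$, and let $\beta_{s,i}$ be equal to $\omega\circ\partial_i$ on tuples of type $s$, and zero elsewhere. If $e_j$ denotes the $j$th coordinate vector, then $\delta\beta_{s,i}$ equals $\omega\circ\partial_i\partial_j$ on tuples of type $s+e_j$. By \eqref{eq:anticommute} and \eqref{eq:Omega},
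\begin{equation}\label{eq:move}
\delta\beta_{s,i}=\Omega_{s+e_{i-1}}-\Omega_{s+e_{i+1}}.
\end{equation}
Any two full types with sum $6$ are joined by a sequence of such moves.
\end{proof}

\begin{lemma}\label{lem:octahedron}
If $t$ is a permutation of $(3,2,1)$, then $\|\Omega_t\|_\infty\le2v_3$. Moreover, $\|\Omega_{(2,2,2)}\|_\infty\le v_8$.
\end{lemma}

\begin{proof}
In the first case, \eqref{eq:Omega} lets us delete from the two smaller colour classes, so $\Omega_t$ is a sum of two volumes. In the second case, let $\{x,x'\}$, $\{y,y'\}$ and $\{w,w'\}$ be the first coordinates of the three colour classes. Up to sign, the value of $\Omega$ is
\[\vol(x,x',y,w)+\vol(x,x',w,y')+\vol(x,x',y',w')+\vol(x,x',w',y).\]
By reflection, it is enough to bound this sum from above. If one of the terms is not positive, the sum is at most $3v_3<v_8$. Otherwise, the dihedral angles of the four tetrahedra along $xx'$ lie in $(0,\pi)$. Their sum is a multiple of $2\pi$, so it equals $2\pi$. An ideal tetrahedron with a dihedral angle $\alpha$ has volume at most
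\[F(\alpha)=-\int_0^\alpha\log\big(2\sin\tfrac u2\big)\,du,\]
which is the volume of the one whose other two angles are equal; this follows by differentiating the Lobachevsky formula \cite[Chapter 7]{Thurston}. The function $F$ is concave on $(0,\pi)$, so the sum is at most $4F(\pi/2)=v_8$.
\end{proof}

\subsection{Summing over a tessellation}
Let $\cT$ be the Farey tessellation of $\bH^2$ by ideal triangles, and let $\Lambda_0\le\PSL_2\bZ$ be a torsion free subgroup of finite index. The vertices of each $\Delta\in\cT$ cut $\partial\bH^2$ into three arcs, which we take to be half-open. Label them $0,1,2$ counterclockwise, making all choices $\Lambda_0$-equivariantly. For $g\in\PSL_2\bR/\Lambda_0$, each labeled triangle $\Delta\in g\cT$ colours $S$ through the second coordinate, and so it defines cocycles $\Omega_{t,\Delta}$. For a given finite tuple in $S$ and almost every $g$, no second coordinate is a vertex of $g\cT$. We consider only such $g$.

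The dual graph of $g\cT$ is a trivalent tree, so three distinct points of the circle have three different colours for exactly one $\Delta\in g\cT$. In particular, a tuple with at most six entries has full type for at most $\binom63$ triangles. Using the invariant probability measure, we can therefore define
\[\Theta_t=\int_{\PSL_2\bR/\Lambda_0}\ \sum_{\Delta\in g\cT}\Omega_{t,\Delta}\ dg.\]
This is a bounded cocycle on $S$, invariant under $\Isom^+(\bH^3)\times\PSL_2\bR$. Summing and integrating \eqref{eq:move} in the same way, we see that any two of the ten cocycles $\Theta_t$ differ by the coboundary of an invariant cochain.

\begin{lemma}\label{lem:norm}
Let $\Theta=\frac1{4v_3}\sum_t\Theta_t+\frac1{v_8}\Theta_{(2,2,2)}$, where $t$ runs over the six permutations of $(3,2,1)$. Then $\|\Theta\|_\infty\le1$.
\end{lemma}

\begin{proof}
Fix a $6$-tuple and $g$. Call $\Delta\in g\cT$ \emph{central} if the tuple has one of the seven types in the statement. Each arc of a central triangle contains at most three entries. Suppose that $\Delta$ and $\Delta'$ are distinct and central. The arc of $\Delta$ that faces $\Delta'$ and the arc of $\Delta'$ that faces $\Delta$ together contain all six entries, so they contain complementary sets of three entries. Hence neither triangle has type $(2,2,2)$. Also, there is no third central triangle, because three sets cannot be pairwise complementary.

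Thus the central triangles are either a single triangle of type $(2,2,2)$, or at most two triangles whose types are permutations of $(3,2,1)$. By Lemma \ref{lem:octahedron}, the integrand defining $\Theta$ is at most $1$ in absolute value.
\end{proof}

\begin{theorem}\label{thm:surface}
If $M$ is a closed oriented hyperbolic $3$-manifold and $\Sigma$ is a closed oriented hyperbolic surface, then $\|M\times\Sigma\|\ge(\frac32+\frac{v_3}{v_8})\|M\|\|\Sigma\|$.
\end{theorem}

\begin{proof}
Choose equivariant maps of sets $\widetilde M\to\partial\bH^3$ and $\widetilde\Sigma\to\partial\bH^2$. Their product turns invariant cochains on $S$ into vertex cochains on $M\times\Sigma$. By \eqref{eq:prism}, the pullback of $\vol$ takes the value $\Vol(M)$ on $[M]$. The orientation cocycle $\ori$ of the circle is the signed area of an ideal triangle divided by $\pi$, so in the same way its pullback takes the value $\mathrm{Area}(\Sigma)/\pi=\|\Sigma\|$ on $[\Sigma]$.

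We evaluate $\Theta_{(4,1,1)}$ on the shuffle product of $\tau=(\xi_0,\dots,\xi_3)\in(\partial\bH^3)^4$ and $\kappa=(\eta_0,\eta_1,\eta_2)\in(\partial\bH^2)^3$. A triangle $\Delta$ contributes only if it gives the $\eta_j$ three different colours. Say that $\eta_j$ has colour $0$. Exactly one shuffle has type $(4,1,1)$, namely the one that takes all three steps of $\tau$ at $\eta_j$, and its sign is $(-1)^{3j}$. As a word it equals $Xyy'$, where $X=(\xi_0,\eta_j)\cdots(\xi_3,\eta_j)$ and $y,y'$ are the other two letters in their original order. We have $\partial_2\partial_1(Xyy')=X$ if $y$ has colour $1$, and $\partial_2\partial_1(Xyy')=-X$ otherwise. The product of this sign with $(-1)^j$ is $\ori(\kappa)$. Hence
\[\Theta_{(4,1,1)}(\tau\times\kappa)=\vol(\tau)\ori(\kappa).\]

The shuffle product of fundamental cycles is a fundamental cycle. So $\Theta_{(4,1,1)}$, and therefore every $\Theta_t$, takes the value $\Vol(M)\|\Sigma\|$ on $[M\times\Sigma]$. By Lemma \ref{lem:norm},
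\[\|M\times\Sigma\|\ge\Theta([M\times\Sigma])=\Big(\frac6{4v_3}+\frac1{v_8}\Big)\Vol(M)\|\Sigma\|=\Big(\frac32+\frac{v_3}{v_8}\Big)\|M\|\|\Sigma\|.\qedhere\]
\end{proof}

\section{Questions}\label{sec:questions}

The constant $c_n$ is optimal for $n=3$ by \cite{BFP15}, and for $n=4$ by Corollary \ref{cor:sharp}. For a closed $(n-1)$-manifold $N$, the prism operator gives $\|N\times I,N\times\partial I\|\le n\|N\|$. So in general the optimal constant lies between $c_n$ and $n/2$.

\begin{question}\label{q:sharp}
Is the constant $c_n$ in Theorem \ref{thm:boundary} optimal for $n\ge5$? If it is not, is the optimal constant still of order $\log n$?
\end{question}

The cancellation in Proposition \ref{prop:model} uses a symmetry of four points in $\bH^3$. A face of a $5$-simplex in $M\times\Sigma$ has five vertices, which in general have no symmetry, and we have no cycle that matches the bound of Theorem \ref{thm:surface}.

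\begin{question}
What is the ratio $\|M\times\Sigma\|/(\|M\|\,\|\Sigma\|)$ for a closed hyperbolic $3$-manifold $M$ and a closed hyperbolic surface $\Sigma$?
\end{question}

\end{document}
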